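# The topological complexity of closed orientable 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine Farber's topological complexity of every closed connected orientable 3-manifold. As a by-product, we give closed aspherical manifolds whose distributional topological complexity is smaller than their topological complexity.

## 1. Introduction

The topological complexity $\mathrm{TC}(M)$ is the least $k$ such that $M\times M$ is covered by $k+1$ open sets, over each of which the endpoint fibration $M^{[0,1]}\to M\times M$ has a section [Fa]. For a closed 3-manifold, $\mathrm{TC}(M)\le 2\operatorname{cat}(M)\le 6$.

The category of closed 3-manifolds was determined in 1992 [GG], and the computation of TC for closed surfaces was completed in 2017 [CV1]. The corresponding problem for TC in dimension three has remained open. The main known exact values are:

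- $\mathrm{TC}(S^3)=1$, and $\mathrm{TC}=3$ for $S^1\times S^2$, $T^3$ and $\mathbb{RP}^3$ [Fa, FTY];
- $\mathrm{TC}=5$ for the other lens spaces [FG], and for oriented circle bundles over orientable hyperbolic surfaces [Gr, Ne];
- $\mathrm{TC}=6$ for hyperbolic manifolds [Dr], and for sums of at least two copies of $\mathbb{RP}^3$ [CV2];
- $\mathrm{TC}=6$ for $S^3/Q_8$ [IM] and, by Minowa's 2026 paper, for all $S^3/Q_{8m}$ [Mi].

For aspherical Seifert manifolds, [DST] gives the range $\{4,5,6\}$ and narrows it to $\{5,6\}$ for large families.

Call a closed orientable 3-manifold $N$ **special** if it has one of the following types.

**(A)** $N$ is aspherical and has an effective circle action without fixed points whose exceptional orbits, if any, have pairwise coprime multiplicities.

**(B)** $N$ is a connected sum of one or more spherical space forms other than $S^3$, whose fundamental groups have pairwise coprime orders and cyclic abelianizations.

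**Theorem.** *Let $M$ be a closed connected orientable 3-manifold. Then*

$$
\mathrm{TC}(M)=\begin{cases}
1&\text{if } M=S^3,\\
3&\text{if } M=\mathbb{RP}^3,\ S^1\times S^2\text{ or }T^3,\\
4&\text{if } M=\#_k(S^1\times S^2),\ k\ge2,\\
5&\text{if } M=N\,\#\,\#_k(S^1\times S^2),\ N\text{ special},\ k\ge0,\ M\ne\mathbb{RP}^3,T^3,\\
6&\text{otherwise.}
\end{cases}
$$

In particular, $\mathrm{TC}(M)$ depends only on $\pi_1(M)$. The new values include:

- $\mathrm{TC}=5$ for the Poincaré sphere, all other Seifert homology spheres except $S^3$, the binary octahedral space form, and the Heisenberg nilmanifolds;
- $\mathrm{TC}=6$ for all aspherical manifolds that are not Seifert fibred, and for all orientable flat manifolds except $T^3$.

Thus a closed orientable aspherical 3-manifold whose group has trivial centre has maximal TC. This answers Question 5.5(a) of Neofytidis [Ne] in dimension three. Non-orientable 3-manifolds are not treated here.

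**Method.** We follow the strategy Jauhari [Ja] uses for distributional category: cap the primary obstruction with the fundamental class, apply Poincaré duality, and transport the result along the collapse maps of a prime decomposition. For TC this gives a single integral homology class $z\star z$, which we compute from the centralizers of $\pi_1(M)$.

The obstruction is due to Costa and Farber [CF]. For abelian groups its homological form appears in [CV3]. The complex $Y$ below is a variant of the one in [FGLO]. Centralizers were used for lower bounds in [FM, Dr, Li], and central subgroups and circle actions for upper bounds in [Gr].

We use the prime decomposition, geometrization and the classification of Seifert manifolds as in [AFW, Or, Sc]. Homology is integral unless stated otherwise, and $H^\Lambda_*$ denotes Borel homology.

## 2. The obstruction

Put $\pi=\pi_1(M)$, $G=\pi\times\pi$ and $X=M\times M$. Let $z\in H_3(\pi)$ be the image of $[M]$. For a cohomology class $a$, write $\bar a=a\times1-1\times a$.

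For a nonempty set $W$, let $E(W)$ be the $\Delta$-complex with one $k$-simplex for each tuple in $W^{k+1}$. It is contractible. Let $G$ act on $Y=E(\pi)$ by $(a,b)x=axb^{-1}$, and put $\bar Y=Y/G$. An element $(a,b)$ fixes some vertex exactly when $a$ and $b$ are conjugate.

If $Z\le\pi$ is central, the action factors through $\bar G=G/\Delta Z$, where $\Delta$ denotes the diagonal. Any homomorphism $\Lambda\to\bar G$ gives a map
$$\kappa:H_*(\Lambda)=H_*^\Lambda(Y)\to H_*(\bar Y).$$
For $\alpha,\beta\in H_*(\pi)$, define $\alpha\star\beta=\kappa(\alpha\times\beta)$. This product is bilinear and natural for homomorphisms of groups.

**Lemma 2.1.** *If $\mathrm{TC}(M)\le k$, there is a $G$-map $\tilde X\to Y^{(k)}$.*

*Proof.* Take sections $s_i$ over $U_0,\dots,U_k$ and a subordinate partition of unity $\varphi_i$. For $(p,q)\in\tilde X$ over $U_i$, the lift of $s_i$ starting at $p$ ends at $x_iq$ for a unique $x_i\in\pi$. These *labels* $x_i$ are locally constant and equivariant. Send $(p,q)$ to $\sum\varphi_ix_i$, ordering the vertices by $i$. ∎

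**Proposition 2.2.** *$\mathrm{TC}(M)=6$ if and only if $z\star z\neq0$.*

*Proof.* All $G$-maps $\tilde X\to Y$ are equivariantly homotopic, and the induced map $f:X\to\bar Y$ sends $[X]$ to $z\star z$. So Lemma 2.1 gives $z\star z=0$ when $\mathrm{TC}(M)\le5$.

Conversely, let $I\subset\mathbb Z\pi$ be the augmentation ideal. The equivariant cocycle $(x_0,x_1)\mapsto x_1-x_0$ on $Y$ pulls back to the canonical class $\mathfrak v\in H^1(X;I)$. By [CF, Theorem 7], $\mathrm{TC}(M)=6$ if and only if $\mathfrak v^6\ne0$.

The sixth cup power of this cocycle descends to a cocycle on $\bar Y$ with values in the coinvariants $(I^{\otimes6})_G=H_0(X;I^{\otimes6})$. Its value on $z\star z$ is $\mathfrak v^6\cap[X]$. If $z\star z=0$, Poincaré duality gives $\mathfrak v^6=0$. ∎

**Lemma 2.3.** *If a normal subgroup $K\le\Lambda$ fixes a vertex of $Y$, then $\kappa$ factors through $H_*(\Lambda/K)$.*

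*Proof.* The fixed complex $Y^K=E(\pi^K)$ is a contractible $\Lambda/K$-complex. Compute $\kappa$ using $Y^K$ in place of $Y$. ∎

In particular, $\alpha\star\alpha=0$ if $\alpha\in H_3(\pi)$ comes from a finite cyclic subgroup $C$. Indeed, take $\Lambda=C\times C$ and $K=\Delta C$, and use $H_6(C)=0$.

**Lemma 2.4.** *Let $S\subset Y$ be an invariant subcomplex containing $E(xC_\pi(b))$ for all $x\in\pi$ and $b\notin Z$. Then $\bar G$ acts freely on the cells outside $S$. Every $\zeta\in H_n(\bar G)$ with $\kappa\zeta=0$ comes from $H_n^{\bar G}(S)$.*

*Proof.* If $(a,b)$ fixes $(x_0,\dots,x_k)$, then $a=x_0bx_0^{-1}$ and each $x_0^{-1}x_i$ commutes with $b$. So either $(a,b)\in\Delta Z$ or the simplex lies in $S$. Hence $H_*^{\bar G}(Y,S)=H_*(\bar Y,S/\bar G)$, and the exact sequence of the pair finishes the proof. ∎

Put $\Gamma=\pi/Z$. Call a nonempty conjugation-invariant family $\mathcal P$ of nontrivial subgroups of $\Gamma$ *admissible* if:

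- distinct members intersect trivially;
- for each $b\notin Z$, the centralizer $C_\pi(b)$ maps into a member.

Call the cosets $\beta=xC\subset\Gamma$, for $C\in\mathcal P$, *blocks*. Write $\tilde x$ and $\tilde\beta$ for the preimages in $\pi$ of a point and a block. Lemma 2.4 applies to $S_{\mathcal P}=\bigcup_\beta E(\tilde\beta)$.

Two distinct blocks share at most one point. Checking one simplex at a time therefore gives an exact sequence
$$0\to\bigoplus_{(x,\beta):\,x\in\beta}C_*(E\tilde x)\to\bigoplus_xC_*(E\tilde x)\oplus\bigoplus_\beta C_*(E\tilde\beta)\to C_*(S_{\mathcal P})\to0.\tag{1}$$
The stabilizer of the block $C$ in $\Gamma\times\Gamma$ is
$$L_C=\{(a,b)\in N_\Gamma(C)\times N_\Gamma(C):ab^{-1}\in C\}.$$

**Lemma 2.5.** *Let $\mathcal P$ be admissible. If $\zeta\in H_n(G)$ and $\kappa\zeta=0$, then the image of $\zeta$ in $H_n(\Gamma\times\Gamma)$ lies in the sum of the images of $H_n(\Delta\Gamma)$ and the groups $H_n(L_C)$.*

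*Proof.* By Lemma 2.4, this image comes from $H_n^{\Gamma\times\Gamma}(\bigcup_\beta E(\beta))$. Apply the analogue of (1) to this subcomplex of $E(\Gamma)$.

There is one orbit of points, with stabilizer $\Delta\Gamma$. Each conjugacy class in $\mathcal P$ gives one orbit of blocks, with stabilizer $L_C$, and one orbit of incident pairs, with stabilizer $\Delta N_\Gamma(C)$. Each inclusion $\Delta N_\Gamma(C)\to L_C$ is split by a projection. Hence the connecting maps in the long exact homology sequence vanish. ∎

## 3. Free products and circle actions

**Lemma 3.1.** *Let $\pi=A*B$ with $A,B\ne1$, and let $\rho:G\to A\times B$ be the product of the two retractions. Let $n\ge4$ be even. If $\zeta\in H_n(G)$ and $\kappa\zeta=0$, then*
$$\rho_*\zeta\in H_n(A\times1)+H_n(1\times B).$$

*Proof.* Take $Z=1$. Let $\mathcal P$ consist of the vertex stabilizers of the Bass–Serre tree and the groups of translations along axes of hyperbolic elements. Edge stabilizers are trivial, so $\mathcal P$ is admissible and each axis has stabilizer $\mathbb Z$ or $D_\infty$.

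Up to conjugacy, $L_C$ is therefore $A\times A$, $B\times B$, $\mathbb Z^2$ or $\mathbb Z^2\rtimes\{\pm1\}$. The last two have $H_n=0$. For the last, its action on the plane gives $H_n\cong H_n(\mathbb Z/2)^4$. Since $H_n(A*B)=H_n(A)\oplus H_n(B)$, Lemma 2.5 gives the claim. ∎

Now suppose $M$ has an effective circle action without fixed points. Let $h\in\pi$ be the central class of a principal orbit, and take $Z=\langle h\rangle$. Let the exceptional orbits $F_i$ have multiplicities $a_i$ and classes $c_i$, so that $c_i^{a_i}=h$. Put
$$A_{ij}=\mathbb Z^2/\langle(a_i,a_j)\rangle\cong\mathbb Z\times\mathbb Z/d_{ij},\qquad d_{ij}=\gcd(a_i,a_j).$$
Map $A_{ij}$ to $\bar G$ by $(s,t)\mapsto(c_i^s,c_j^t)$. Note that $H_6(A_{ij})=\mathbb Z/d_{ij}$.

**Lemma 3.2.** *We have $z\star z\in\sum_{i\ne j}\kappa H_6(A_{ij})$. In particular, $z\star z=0$ if the multiplicities are pairwise coprime.*

*Proof.* Let $S^1$ act diagonally on $X$. The Borel construction $X_{hS^1}$ has fundamental group $\bar G$, so $X\to B\bar G$ factors through it. The action is free outside $\Sigma=\bigsqcup_{i,j}F_i\times F_j$. Since $\dim X/S^1=5$,
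$$H_6^{S^1}(X,\Sigma)=H_6(X/S^1,\Sigma/S^1)=0.$$
Also $(F_i\times F_j)_{hS^1}=K(A_{ij},1)$. Thus the image of $[X]$ in $H_6(\bar G)$ comes from $\bigoplus_{i,j}H_6(A_{ij})$.

For $i=j$, the subgroup generated by $(1,1)$ fixes the vertex $1$ and has quotient $\mathbb Z$. Lemma 2.3 removes these terms. ∎

## 4. Aspherical manifolds

**Proposition 4.** *If $M$ is aspherical, then $z\star z=0$ exactly when $M$ has type (A).*

Lemma 3.2 gives one direction. For the other, note that an orientable Seifert manifold with orientable base carries a circle action along its fibres. Every orientable flat manifold has such a fibration, except the Hantzsche–Wendt manifold. So the four cases below cover all aspherical manifolds not of type (A).

### 4.1. Manifolds that are not Seifert fibred

Take $Z=1$. The class $z\times z$ generates $H_6(G)=\mathbb Z$.

If a centralizer $C=C_\pi(g)$ is infinite cyclic, it is its own normalizer. Indeed, its normalizer is torsion-free and contains $C$ with index at most two, so is cyclic.

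If $M$ is hyperbolic, the centralizers of nontrivial elements form an admissible family with $L_C=\mathbb Z^2$. Lemma 2.5 gives $z\star z\ne0$.

Otherwise, let $T$ be the Bass–Serre tree of the nontrivial JSJ decomposition. Its vertex and edge groups $\pi_v,\pi_e$ have cohomological dimension at most two. By Jaco–Shalen and Johannson, every noncyclic centralizer of a nontrivial element lies in a vertex group [Fr, Theorem 1.1].

Hence the centralizer of a nontrivial elliptic element fixes a vertex. The centralizers of hyperbolic elements are infinite cyclic, and they intersect one another and all vertex groups trivially.

Let $S_T=\bigcup_{x,v}E(x\pi_v)$. There is an exact sequence
$$0\to\bigoplus_e\bigoplus_{x\pi_e}C_*(E(x\pi_e))\to\bigoplus_v\bigoplus_{x\pi_v}C_*(E(x\pi_v))\to C_*(S_T)\to0.$$
Indeed, the summands containing a simplex $(x_0,\dots,x_k)$ form the chain complex of the subtree fixed by all $x_0^{-1}x_i$. The summands have stabilizers $\pi_{xe}\times\pi_e$ and $\pi_{xv}\times\pi_v$, of cohomological dimension at most four. So $H_6^G(S_T)=0$.

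Let $S$ be the union of $S_T$ and all $E(xC)$, where $C$ is the centralizer of a hyperbolic element. Then $H_*^G(S,S_T)$ is a direct sum of groups $H_*(C\times C,\Delta C)$, which vanish in degree six. Thus $H_6^G(S)=0$, and Lemma 2.4 gives $z\star z\ne0$.

### 4.2. Orientable base, with $d_{ij}>1$ for some $i\ne j$

For an orientable aspherical Seifert manifold with fibre class $h$, the group $\Gamma=\pi/\langle h\rangle$ acts properly and faithfully on $\Pi=\mathbb E^2$ or $\mathbb H^2$. It acts by isometries and contains no reflections. In the present case it preserves orientation.

Let $z'\in H_3(\Gamma)$ be the image of $z$. By naturality it suffices to show $z'\star z'\ne0$.

We apply Lemma 2.5 to the group $\Gamma$ with trivial central subgroup. Let $\mathcal P$ consist of the nontrivial point stabilizers together with:

- the maximal infinite cyclic subgroups, if $\Pi=\mathbb H^2$;
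- the full translation subgroup, if $\Pi=\mathbb E^2$.

These are exactly the centralizers of nontrivial elements, and they form an admissible family.

The fibre $F_i$ corresponds to an orbit $\Gamma o_i$. The stabilizer $C_i$ of $o_i$ has order $a_i$ and is generated by the image of $c_i$. Excision and the Thom isomorphism give
$$\lambda_i:H_3(\Gamma)\to H_3^\Gamma(\Pi,\Pi\setminus\Gamma o_i)\cong H_1(C_i).$$
The equivariant projection $\tilde M\to\Pi$ is a submersion, and the preimage of $\Gamma o_i$ is the full lift of $F_i$. So $\lambda_i(z')=\pm[c_i]$.

Put $O=\Gamma o_i\times\Gamma o_j$. The analogous map
$$\lambda:H_6(\Gamma\times\Gamma)\to H_6^{\Gamma\times\Gamma}(\Pi^2,\Pi^2\setminus O)\cong H_2(C_i\times C_j)=\mathbb Z/d_{ij}$$
sends $z'\times z'$ to the generator $\pm[c_i]\times[c_j]$.

For $L\le\Gamma\times\Gamma$, the restriction of $\lambda$ to $H_6(L)$ factors through a sum of groups $H_2(L_o)$, with $o\in O$. It therefore vanishes if all stabilizers $L_o$ are cyclic. Write $o=(p,q)$, so that $p\ne q$.

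- If $L=\Delta\Gamma$, then $L_o=1$.
- If $L=L_C$ with $C$ finite, then $L=C\times C$. One of $C\cap\Gamma_p$ and $C\cap\Gamma_q$ is trivial, so $L_o$ is cyclic.
- If $L=L_C$ with $C$ torsion-free, the first projection embeds $L_o$ in $\Gamma_p$, since its kernel is $C\cap\Gamma_q=1$.

Lemma 2.5 now gives $z'\star z'\ne0$.

### 4.3. Non-orientable base, with $M$ not flat

Keep $\Gamma$ and $\Pi$ as above. Write $\pi=\pi^+\sqcup\pi^-$ according to the effect on the orientation of $\Pi$. Elements of $\pi^+$ commute with $h$. Elements of $\pi^-$ invert $h$ and act as glide reflections.

For a glide axis $\ell$, let $K_\ell\le\pi$ be its stabilizer. Since $\Gamma$ has no reflections, $K_\ell/\langle h\rangle$ is infinite cyclic. So $K_\ell$ has cohomological dimension two. It is its own normalizer, because it determines $\ell$. Also $K_\ell\cap K_{\ell'}\subset\pi^+$ for $\ell\ne\ell'$.

We claim that for $u\ne1$, the centralizer $C_\pi(u)$ lies in $\pi^+$ or in some $K_\ell$. Suppose $u$ commutes with $g\in\pi^-$, of axis $\ell$. Then $u\in K_\ell\setminus\langle h\rangle$, so $u^2$ translates nontrivially along $\ell$. It suffices to show that each $s\in C_\pi(u)\cap\pi^+$ preserves $\ell$.

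In $\mathbb H^2$ this holds because $\ell$ is the axis of $u^2$. In $\mathbb E^2$, the element $s$ acts as a translation. If it were not parallel to $\ell$, then $h,s,u^2$ would generate $\mathbb Z^3$, and $M$ would be flat. This proves the claim.

Lemma 2.4, with $Z=1$, therefore applies to
$$S=S^0\cup\bigcup_{x,\ell}E(xK_\ell),\qquad S^0=E(\pi^+)\sqcup E(\pi^-).$$
Let $G^+$ be the index-two subgroup of $G$ preserving $\pi^+$. Then $H_6^G(S,S^0)$ is a sum of groups $H_6(K_\ell\times K_\ell,(K_\ell\times K_\ell)\cap G^+)$, which vanish by dimension.

Thus $H_6^G(S)$ and $H_6^G(S^0)=H_6(G^+)$ have the same image in $H_6(G)=\mathbb Z$, namely $2\mathbb Z$. Hence $z\star z\ne0$.

### 4.4. The Hantzsche–Wendt manifold

Let $\phi:\pi\to V=(\mathbb Z/2)^2$ be the holonomy. The group $V$ fixes no nonzero translation. For $g\ne1$, the element $g^2$ is a nonzero translation, so $\phi(C_\pi(g))\ne V$. Lemma 2.4, with $Z=1$, applies to the union $S$ of the $E(\phi^{-1}W)$ over two-element subsets $W\subset V$.

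Let $T$ be the complete graph on $V$, barycentrically subdivided. Let $G$ act on $T$ through $\delta(a,b)=\phi(a)-\phi(b)$. There is an equivariant map $S\to T$.

The quotient $T/V$ is a tripod, and $\Phi=\pi_1(T_{hV})$ is $\mathbb Z/2*\mathbb Z/2*\mathbb Z/2$. Dividing $\Phi$ by the commutator subgroup of $\pi_1(T)$ gives an extension
$$1\to A=H_1(T)\to\Lambda\to V\to1.$$
Here $A^V=0$, because $A$ is torsion-free and $T/V$ is a tree. The extension does not split: since $H_2(\Phi)=0$, the transgression $H_2(V)=\mathbb Z/2\to A_V$ is injective. Let $\varepsilon\in H^2(V;A)$ be the extension class.

Suppose $z\star z=0$. Then $[X]$ comes from $H_6^G(T)$. The class $\delta^*\varepsilon$ vanishes on $T_{hG}$, since $T_{hG}\to BV$ factors through $B\Lambda$. Hence $\delta^*\varepsilon\cap[X]=0$, and Poincaré duality gives $\delta^*\varepsilon=0$.

So $\delta$ lifts to $\psi:G\to\Lambda$. The subgroups $\psi(\pi\times1)$ and $\psi(1\times\pi)$ commute, and both surject onto $V$. Therefore $\psi(1\times\pi)\cap A\subset A^V=0$, and $\psi(1\times\pi)$ splits the extension. This contradiction completes the proof of Proposition 4. ∎

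## 5. Spherical manifolds

By the classification [Or, Chapter 6], a finite $\pi$ is the product of a cyclic group and a group $\pi_0$ of coprime order, where $\pi_0$ is one of:

1. a group with cyclic Sylow subgroups;
2. $Q_{8m}$;
3. a generalized binary tetrahedral group, or the binary icosahedral group $I^*$;
4. the binary octahedral group $O^*$.

All odd Sylow subgroups are cyclic, and $H_1(M)$ is noncyclic exactly in case 2. In case 3 there is a circle action with multiplicities $(2,3,3)$ or $(2,3,5)$. The only groups with $|H_1|\le2$ are $1$, $\mathbb Z/2$, $O^*$ and $I^*$. The class $z$ generates $H_3(\pi)=\mathbb Z/|\pi|$.

**Proposition 5.** *If $M$ is spherical, then $z\star z=0$ exactly when $H_1(M)$ is cyclic.*

*Proof.* Write $z=\sum z_p$ as a sum of primary components. Then $z\star z=\sum z_p\star z_p$, and $z_p$ comes from a Sylow subgroup. By the remark after Lemma 2.3, $z\star z=z_2\star z_2$, and this is zero in case 1. In case 3 it is also killed by 3, by Lemma 3.2, so it is zero.

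**Case 4.** The class $z_2$ comes from $O^*$, so we may assume $\pi=O^*$, a group of unit quaternions. Its elements of order four form two conjugacy classes. One consists of $\pm i,\pm j,\pm k$. The other consists of the twelve elements such as $(\pm j\pm k)/\sqrt2$.

The circle action has $h=-1$ and multiplicities $(2,3,4)$. Up to conjugacy, the fibres of multiplicities 2 and 4 have classes
$$\alpha=(j+k)/\sqrt2,\qquad c=(\pm1\pm i)/\sqrt2.$$
By Lemma 3.2 and the symmetry of the two factors, it suffices to treat the pair $(2,4)$. The corresponding group is $\mathbb Z/2\times\mathbb Z$, whose generators map to $t=(\alpha,c^2)$ and $\gamma=(1,c)$ in $\bar G$.

For $g$ in the centralizer $C_{\bar G}(t)$, put
$$\theta(g)=\kappa([\mathbb{RP}^5]\times[g]),$$
using the multiplication map $\langle t\rangle\times C_{\bar G}(t)\to\bar G$. This is a homomorphism with $2\theta=0$, and we must show $\theta(\gamma)=0$.

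Since $H_6(\mathbb Z/2)=0$, we have $\theta(t)=0$. By Lemma 2.3, also $\theta(g)=0$ whenever $g$ fixes a vertex.

Consider $g_1=(i,j)$ and $g_2=(i\alpha,cj)$. Each conjugates $t$ to $(-\alpha,-c^2)$, which equals $t$ in $\bar G$. Each has conjugate coordinates, so fixes a vertex. Finally,
$$t\,g_2\,g_1^{-1}=(\alpha,c^2)(\alpha^{-1},c)=\gamma^3.$$
Hence $\theta(\gamma)=0$.

**Case 2.** The group $\pi$ retracts onto its quaternion Sylow subgroup, and $z$ maps to a generator. So we may assume $\pi$ is a quaternion 2-group. This case is due to [IM, Mi], and we include a short proof.

Take $Z=\{\pm1\}$. The maximal cyclic subgroups of $\Gamma$ form an admissible family. By Lemma 2.5, it suffices to find a class in $H^6(\Gamma\times\Gamma;\mathbb F_2)$ that is nonzero on $X$ and vanishes on $\Delta\Gamma$ and every $L_C$. We use the cohomology rings in [AM, IV.2].

If $\pi=Q_8$, then
$$H^*(M;\mathbb F_2)=\mathbb F_2[x,y]/(r,\mathrm{Sq}^1r),\qquad r=x^2+xy+y^2.\tag{2}$$
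The groups $L_C$ are the kernels of $\bar x$, $\bar y$ and $\bar x+\bar y$, and they contain $\Delta\Gamma$. So
$$D=\bar x\bar y(\bar x+\bar y)\tag{3}$$
vanishes on all of them. It is nonzero on $X$, since its component of bidegree $(2,1)$ is $x^2\times y+y^2\times x$. By Poincaré duality and (2), a suitable multiple of $D$ is the required class.

If $|\pi|\ge16$, then $\Gamma$ is dihedral. Let $p,q\in H^1(\Gamma;\mathbb F_2)$ be dual to two generating reflections. Then $H^*(M;\mathbb F_2)=\mathbb F_2[p,q]/(pq,p^3+q^3)$. Use the class $(\bar p+\bar q)(p^2\times q^3)$, which restricts to $p^3\times q^3\ne0$ on $X$.

Its first factor vanishes on $\Delta\Gamma$, and on $L_C$ for the rotation subgroup $C$. Its second factor vanishes on the other $L_C$, because one of $p,q$ vanishes on the normalizer of each reflection subgroup. ∎

## 6. Lower bounds below the maximum

**Lemma 6.1.** *If $M=N\,\#\,\#_k(S^1\times S^2)$ with $N$ special and $k\ge1$, then $\mathrm{TC}(M)\ge5$.*

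*Proof.* Write $\pi=A*B$, with $A=\pi_1(N)$ and $B$ free. Let $b\in H^2(M)$ be Poincaré dual to a free generator $\gamma$ of $B$. The image of $\bar b\cap[X]$ in $H_4(G)$ is $\zeta=\pm\gamma\times z\pm z\times\gamma$.

The class $\rho_*\zeta=\pm z_N\times\gamma$ is nonzero in $H_3(A)\otimes H_1(B)$. By Lemma 3.1, $\kappa\zeta\ne0$. Choose $u\in H^4(\bar Y;\mathbb Q/\mathbb Z)$ that is nonzero on $\kappa\zeta$. Then $f^*u\cup\bar b\ne0$.

Suppose there were sections over a cover $U_0,\dots,U_4$. By the construction of Lemma 2.1, $f$ deforms into $\bar Y^{(3)}$ over $U_0\cup\dots\cup U_3$, so $f^*u$ vanishes there. Also $\bar b$ vanishes on $U_4$. Their product would then be zero. ∎

**Lemma 6.2.** *If $M\ne T^3$ has type (A), then $\mathrm{TC}(M)\ge5$.*

*Proof.* The orientable Euclidean orbifolds with cone points have orders $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. So the base of $M$ is hyperbolic, or $M$ is a nontrivial circle bundle over $T^2$. In both cases, with $Z=\langle h\rangle$, the maximal cyclic subgroups of $\Gamma$ form an admissible family $\mathcal P$.

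Choose a surface subgroup $\Gamma'\le\Gamma$ of finite index. Let $\pi'$ be its preimage and $M'$ the corresponding cover. Then $X'=M'\times M'$ is a principal circle bundle over $B=X'/S^1$. This is a closed aspherical 5-manifold with group $\Lambda=(\pi'\times\pi')/\Delta Z$.

Consider the $\Lambda$-stabilizers in (1). Those of points and incident pairs lie in extensions of a subgroup of $\Gamma'$ by $\mathbb Z$, so have cohomological dimension at most three. Those of blocks have infinite index in $\Lambda$. They are groups of noncompact aspherical 5-manifolds, so have dimension at most four.

Hence $H^5_\Lambda(S_{\mathcal P};\mathbb Z\Lambda)=0$. The action is free outside $S_{\mathcal P}$, so also $H^5_\Lambda(Y^{(4)}\cup S_{\mathcal P};\mathbb Z\Lambda)=0$.

If $\mathrm{TC}(M)\le4$, Lemma 2.1 therefore shows that $H^5(B;\mathbb Z\Lambda)\to H^5(X';\mathbb Z\Lambda)$ is zero. But this map is the injection $\mathbb Z=H^5_c(\tilde B)\to H_c^5(\tilde B\times S^1)$. ∎

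The next lemma adapts the lens space argument of [FG] to a pair of covers.

**Lemma 6.3.** *Let $A,B\le\pi$ have finite index and cyclic abelianizations of orders $n'\ge3$ and $n$. Let $\chi_1:A\to\mathbb Z/n$ and $\chi_2:B\to\mathbb Z/n$ be injective on the abelianizations. Suppose $\chi_1(a)=\chi_2(b)$ whenever $a$ and $b$ are conjugate in $\pi$. Then $\mathrm{TC}(M)\ge5$.*

*Proof.* The character $\chi(a,b)=\chi_1(a)-\chi_2(b)$ kills all stabilizers of the action of $A\times B$ on $Y$. So $\mathbb Z/n$ acts freely on the 4-dimensional complex $Y^{(4)}/\ker\chi$.

Let $M_A,M_B$ be the covers corresponding to $A,B$, and let $\beta$ be the integral Bockstein. If $\mathrm{TC}(M)\le4$, Lemma 2.1 gives $\chi(\beta\chi)^2=0$ in $H^5(M_A\times M_B;\mathbb Z/n)$.

Put $y_i=\beta\chi_i$. Then $(\beta\chi)^2=-2\,y_1\times y_2$. The slant product of $\chi(\beta\chi)^2$ with $[M_B]$ is
$$\pm2\langle\chi_2y_2,[M_B]\rangle\,y_1\in H^2(M_A;\mathbb Z/n).$$
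The pairing is a unit mod $n$, because the linking form is nonsingular. The class $y_1$ has order $n'\ge3$. So this slant product is nonzero, a contradiction. ∎

Taking $A=B=\pi$ handles every $M$ whose first homology is finite cyclic of order at least three. For $\pi=O^*$, take $A=\langle\alpha\rangle$ and $B=\langle c\rangle$ from Section 5, with $n=8$. The only conjugate pairs are $(1,1)$ and $(-1,-1)$, so the lemma applies.

**Lemma 6.4.** *The Poincaré sphere has $\mathrm{TC}\ge5$.*

*Proof.* Let $P=Q_8\le\pi=I^*$, $Z=\{\pm1\}$ and $V=P/Z$. Put $H=P\times P$ and $\bar H=H/\Delta Z$. The normalizer of $P$ is $P\sqcup wP\sqcup w^2P$, with $w$ of order three.

*The non-free part.* Suppose $(a,b)\in H\setminus\Delta Z$ fixes a simplex with first vertex $x$. Distinct Sylow 2-subgroups of $A_5$ intersect trivially, so $x$ normalizes $P$. All vertices of the simplex lie in $xC_\pi(b)=x\langle b\rangle$. Thus $\bar H$ acts freely outside $S=S_0\sqcup S_1\sqcup S_2$, where
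$$S_j=\bigcup_{x\in w^jP,\ b\in P\setminus Z}E(x\langle b\rangle).$$

*Cohomology classes.* Let $R=H^*(V\times V;\mathbb F_2)$. By (2), the cohomology of $X'=(S^3/P)^2$ is $R/J$, where $J=(r_1,r_2,\mathrm{Sq}^1r_1,\mathrm{Sq}^1r_2)$.

The class $r$ in (2) classifies the extension $P\to V$. Hence $r_1$ and $r_2$ both pull back to the class $e\in H^2(\bar H;\mathbb F_2)$ of the extension $H\to\bar H$.

The complex $S_0$ is a union of three invariant subcomplexes, one for each subgroup $\langle b\rangle$. In Borel cohomology, $\bar x$, $\bar y$ and $\bar x+\bar y$ vanish on these respectively. So the class $D_0=D$ of (3) vanishes in $H^3_{\bar H}(S_0;\mathbb F_2)$.

Twisting the first factor by conjugation with $w^j$ gives classes $D_j\in R\setminus J$ that vanish on $S_j$. Fix $u\in R^6\setminus J$. Poincaré duality gives $u\in D_jR+J$ for each $j$.

*A truncated homology theory.* Let $F$ be a free $\mathbb ZH$-resolution of $\mathbb Z$, and let $F'$ be its complex of $\Delta Z$-coinvariants. Let $K$ be the quotient complex $F'_1/\partial F'_2\to F'_0$. Then $H_0(K)=\mathbb Z$ and $H_1(K)=\mathbb Z/2$.

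For pairs of $\bar H$-complexes define $\mathcal H_n(-)=\operatorname{Tor}_n^{\mathbb Z\bar H}(K,C_*(-))$. The natural map $H_n^H\to H_n^{\bar H}$ factors through $\mathcal H_n$. There is an exact sequence
$$\mathcal H_6(\mathrm{pt})\to H_6(\bar H)\xrightarrow{\ e\,\cap\ }H_4(\bar H;\mathbb F_2).\tag{4}$$
The last map is the differential $d^2$ of the Lyndon–Hochschild–Serre spectral sequence.

*The contradiction.* Suppose $\mathrm{TC}(M)\le4$, and put $W=Y^{(4)}\cup S$. By Lemma 2.1, the image of $[X']$ in $H_6(H)$ comes from $H_6^H(W)$.

The complex $C_*(W,S)$ is $\mathbb Z\bar H$-free and lies in degrees at most four, while $K$ lies in degrees at most one. So $\mathcal H_6(W,S)=0$. The image of $[X']$ in $H_6(\bar H)$ is therefore a sum $\xi_0+\xi_1+\xi_2$, with $\xi_j$ coming from $\mathcal H_6(S_j)$.

By (4), $\xi_j$ annihilates all multiples of $e$. As an integral class, it also annihilates the image of $\mathrm{Sq}^1$. Since
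$$(\mathrm{Sq}^1e)\,g=\mathrm{Sq}^1(eg)+e\,\mathrm{Sq}^1g,$$
it annihilates $J$. It annihilates $D_jR$ because it comes from $S_j$. Thus $\langle u,\xi_j\rangle=0$ for all $j$, contradicting $\langle u,[X']\rangle=1$. ∎

**Lemma 6.5.** *If $M=\#_k(S^1\times S^2)$ with $k\ge2$, then $\mathrm{TC}(M)=4$.*

*Proof.* Since $\operatorname{cat}(M)=2$ [GG], we have $\mathrm{TC}(M)\le4$. Suppose there are sections $s_i$ over a cover $U_0,\dots,U_3$. Take $\varphi_i$ and labels $x_i$ as in Lemma 2.1.

Let $\theta=(a_1,a_2):\pi\to\mathbb Z^2$ be onto. We use rational coefficients. Choose $b_1,b_2\in H^2(M)$ with $\langle a_ib_j,[M]\rangle=\delta_{ij}$. Since $a_1a_2=0$,
$$\bar a_1\bar a_2\,(b_1\times1)(1\times b_2)\ne0.\tag{5}$$

Let $U_{ijl}$ be the open and closed subset of $U_i\cap U_j\cap U_l$ where $\theta(x_i),\theta(x_j),\theta(x_l)$ are affinely independent. We claim that both projections $U_{ijl}\to M$ are zero on $H^2$. They are homotopic, so it suffices to treat the first projection $p$ on one component $U$.

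The loops $s_is_j^{-1}$ and $s_is_l^{-1}$ give self-homotopies of $p$. Their tracks $g,g'\in\pi$ have independent images under $\theta$, so they do not commute. The group $p_*\pi_1(U)$ commutes with both. Since $\pi$ is free, this group is trivial.

Let $\Phi:U\times S^1\to M$ be the first homotopy. For $\sigma\in H_2(U)$, write $\Phi_*(\sigma\times[S^1])=d[M]$. Then
$$d\,\langle ab,[M]\rangle=\pm a(g)\,\langle b,p_*\sigma\rangle\qquad(a\in H^1(M),\ b\in H^2(M)).$$
As a bilinear form, the left side has rank $0$ or $k$, and the right side has rank at most one. So both vanish, and $p_*\sigma=0$. This proves the claim.

The formula $\sum\varphi_i\theta(x_i)$ defines a map $\Theta:X\to T^2$, which pulls the orientation class back to $\bar a_1\bar a_2$. Choose a point of $T^2$ outside the images of the countably many lines through two lattice points. Let $\Sigma$ be its preimage. Then $\bar a_1\bar a_2$ vanishes on $X\setminus\Sigma$. Each point of $\Sigma$ lies in some $U_{ijl}$ with $\varphi_i\varphi_j\varphi_l>0$.

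Let $W$ be the union of the components of $\{\varphi_0\varphi_1\varphi_2\varphi_3>0\}$ that meet $\Sigma$. Each such component lies in some $U_{ijl}$.

The rest of $\Sigma$ is the disjoint union of the four compact sets $\Sigma\cap\{\varphi_m=0\}$. Each lies in the $U_{ijl}$ with complementary indices. Choose disjoint open neighbourhoods of them inside those sets, with union $W'$.

By the claim, $b_1\times1$ vanishes on $W$ and $1\times b_2$ vanishes on $W'$. Since $X=(X\setminus\Sigma)\cup W\cup W'$, this contradicts (5). ∎

## 7. Proof of the Theorem

Write $M=N\,\#\,\#_k(S^1\times S^2)$ and $N=N_1\#\cdots\#N_m$, where each $N_i$ is aspherical or is a spherical space form other than $S^3$. If $m=0$, the known values and Lemma 6.5 give the result. Assume $m\ge1$.

We have $z=\sum z_i$. Here $z_i$ generates $H_3(\pi_1N_i)$, which is infinite cyclic in the aspherical case and has order $|\pi_1N_i|$ in the spherical case.

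- If some $z_i\star z_i\ne0$, retracting onto $\pi_1N_i$ gives $z\star z\ne0$.
- If $z_i\otimes z_j\ne0$ for some $i\ne j$, retract onto $\pi_1N_i*\pi_1N_j$. Then $\rho_*(z\times z)=z_i\times z_j$, so Lemma 3.1 and the Künneth theorem give $z\star z\ne0$.
- If neither happens, bilinearity gives $z\star z=0$.

The tensors $z_i\otimes z_j$ with $i\ne j$ all vanish exactly when $m=1$, or all the groups are finite of pairwise coprime orders. By Propositions 2.2, 4 and 5, $\mathrm{TC}(M)\le5$ if $N$ is special, and $\mathrm{TC}(M)=6$ otherwise.

Let $N$ be special and $M\ne\mathbb{RP}^3,T^3$. It remains to show $\mathrm{TC}(M)\ge5$. Lemma 6.1 handles $k\ge1$, so let $k=0$. Lemma 6.2 handles type (A).

In type (B), $H_1(M)$ is finite cyclic. Lemma 6.3 applies if its order is at least three. Otherwise every summand has group $\mathbb Z/2$, $O^*$ or $I^*$. These all have even order, so there is only one summand. Lemmas 6.3 and 6.4 handle $O^*$ and $I^*$. ∎

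## 8. A consequence for distributional complexity

One has $\mathrm{dTC}(M)\le k$ if each pair $(p,q)$ can be assigned, continuously, a probability measure supported on at most $k+1$ paths from $p$ to $q$ [DJ]. Jauhari and Knudsen [JK] note that no torsion-free group was known for which dTC and TC differ.

**Corollary.** *The Klein bottle has $\mathrm{dTC}\le3<4=\mathrm{TC}$. The orientable flat 3-manifold with holonomy $\mathbb Z/2$ has $\mathrm{dTC}\le5<6=\mathrm{TC}$.*

*Proof.* For $n=1,2$, these manifolds are the quotients of $\mathbb R\times\mathbb R^n$ by the group generated by $\mathbb Z^n$ and $(s,y)\mapsto(s+1,-y)$. Put
$$\eta_1(s)=\max(0,1-|s|),\qquad \eta_2(y)=\max\bigl(0,\,1-\max(|y_1|,|y_2|,|y_1-y_2|)\bigr).$$
Each $\eta_n$ is even. Its $\mathbb Z^n$-translates form a partition of unity with at most $n+1$ nonzero terms at each point.

Fix a lift $(s,y)$ of $p$. For every lift $(s',y')$ of $q$, give the projected straight segment the weight $\eta_1(s-s')\eta_n(y-y')$. The resulting probability measure is independent of the chosen lift, varies continuously, and is supported on at most $2(n+1)$ paths.

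The Klein bottle has $\mathrm{TC}=4$ [CV1]. The 3-manifold has a circle action with multiplicities $(2,2,2,2)$, so it has $\mathrm{TC}=6$ by Section 4.2. ∎
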